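\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
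\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\numberwithin{equation}{section}

\begin{document}

\title[Period and index for curves over number fields]{Period and index over function fields of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16K50, 14F22, 11G30}

\begin{abstract}
Let $F$ be the function field of a curve over a number field, and let $\alpha\in\Br(F)$ have odd period. Granting the finiteness of Tate--Shafarevich groups, we prove that the index of $\alpha$ divides the cube of its period, and that index and period agree when $\alpha$ is everywhere locally trivial.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and let $\alpha\in\Br(F)$. The period $\per(\alpha)$ is the order of $\alpha$, and the index $\ind(\alpha)$ is the degree of the division algebra representing it. The two have the same prime factors, and the period--index problem asks for an exponent $d$, depending only on $F$, with $\ind(\alpha)\mid\per(\alpha)^d$. For number fields one can take $d=1$. One can take $d=2$ for function fields of curves over $p$-adic fields, by Saltman \cite{Sal} and Parimala--Suresh \cite{PS}, and for function fields of surfaces over finite fields, by Lieblich \cite{L3}. For function fields of curves over number fields, and already for $\Q(t)$, the existence of $d$ is a long-standing question. In this article we answer it for classes of odd period, granting the finiteness of Tate--Shafarevich groups.

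If $C$ is a curve over a number field $K$, we call $\alpha\in\Br(K(C))$ \emph{locally trivial} when it vanishes over $K_v(C)$ for every finite place $v$. This holds, for instance, for every class in the Brauer group of a regular proper model of $C$ over the integers of $K$.

\begin{mainthm}
Let $C$ be a curve over a number field $K$, and let $\alpha\in\Br(K(C))$ have odd period. Assume that Jacobians over number fields have finite Tate--Shafarevich groups. Then:
\begin{enumerate}
\item If $\alpha$ is locally trivial, $\ind(\alpha)=\per(\alpha)$.
\item In general, $\ind(\alpha)$ divides $\per(\alpha)^3$.
\end{enumerate}
\end{mainthm}

The finiteness hypothesis is used only in Lemma~\ref{rank}. A proof of it has recently been announced by OpenAI (see the introduction of \cite{Geh}); we have not examined that proof, and so keep the hypothesis in the statement. We say nothing about even periods. The exponent in (2) cannot be lowered to $1$. The expected value is $2$, which we do not reach.

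The closest earlier work uses moduli spaces of twisted vector bundles. Lieblich proved the analogue of (1) for surfaces over finite fields \cite{L1}, and related the problem for arithmetic surfaces to the Hasse principle for these spaces \cite{L2}. Lieblich, Parimala and Suresh \cite{LPS} obtained a period--index bound for totally imaginary $K$ by assuming Colliot-Th\'el\`ene's conjecture on zero-cycles. Iyer and Parimala \cite{IP} proved unconditionally that locally trivial classes of period $2$ have index $2$ on curves of genus $2$ with a rational point. Our theorem allows any curve and any number field, and needs no Hasse principle for the moduli spaces.

Part (2) is deduced from part (1). To prove (1) for a class of prime period $p$, we look for a cyclic cover $Y\to C$ of degree $p$ which splits $\alpha$. This amounts to finding a point of a certain kind on the Prym variety of $Y$. We follow the plan of Swinnerton-Dyer \cite{CSS,SD}: show by a parity argument that some point of infinite order exists, and twist until descent leaves room for only the point we want. As in Mazur--Rubin \cite{MR1}, the parity comes from a dihedral structure. We compute it by comparing Birch--Swinnerton-Dyer quotients, as in \cite{DD,DGKM}.

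The descent involves two Selmer groups, one attached to $C$ and one to the branch locus. We modify them at auxiliary primes, in the manner of Ramakrishna \cite{Ram} and Mazur--Rubin \cite{MR2}. Nothing is assumed about the Galois action on the $p$-torsion of the Jacobian of $C$, and so the first group may contain classes which vanish at every place and survive every twist. We deal with these by \emph{enlarging} the second group until it pairs non-trivially with them, and only then cutting it down. See Theorem~\ref{twist}.

\begin{notation}
Curves are smooth, projective and geometrically connected. The letter $p$ denotes an odd prime. From Section~\ref{prelims} on, number fields and local fields contain $\mu_p$, which we identify with $\F_p$. Local fields are completions of number fields at finite places, and all places are finite. We write $H^i(X)$ for $H^i(X_{\text{\'et}},\F_p)$, and write $H^1(k)=k^\times/k^{\times p}$ additively. A subspace is \emph{Lagrangian} if it is its own annihilator. The eigenspaces of an involution $\tau$ on $M$ are $M^\pm$.
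\end{notation}

\section{Preliminaries}\label{prelims}

We collect the duality theorems that we need, set up descent for a cyclic cover, and outline the argument.

\subsection{Duality}\label{duality}

Let $C$ be a curve over a local field. Evaluation at closed points identifies $\Br(C)$ with the group of continuous characters of finite order of $\Pic(C)$, and restriction to a finite cover is adjoint to the norm \cite{Lic}. For $U\subseteq C$ open, cup product gives a perfect pairing $H^2_c(U)\times H^2(U)\to\F_p$. For $U=C$ it is symmetric and $\Pic(C)/p$ is Lagrangian.

Suppose $C$ has good reduction and the residue characteristic is not $p$. Then the smooth model has trivial Brauer group. The group $\Pic(C)/p$ agrees with that of the special fibre, and is the group of unramified classes in $H^2(C)$. By class field theory, its dual is the group of unramified classes in $H^1(C)$.

Over a number field, the local pairings of two global classes sum to zero. Let $\Sigma$ be a finite set of places containing those above $p$, and let $\cO_\Sigma$ be the ring of $\Sigma$-integers. If $\mathcal C/\cO_\Sigma$ is a smooth proper curve and $\mathcal B/\cO_\Sigma$ is finite \'etale, then the images of
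\begin{equation}\label{PT}
H^2(\mathcal C)\to\bigoplus_{v\in\Sigma}H^2(C_v),\qquad H^1(\mathcal B)\to\bigoplus_{v\in\Sigma}H^1(B_v)
\end{equation}
are Lagrangian (Poitou--Tate duality; see \cite[Chapter II]{ADT} and \cite{Sai}). We shall use the following consequence.
\begin{enumerate}
\item[(E)] Prescribe classes in $H^1(B_v)$ for $v\in\Sigma$, and valuations modulo $p$ at finitely many other places of $B$. If these data are orthogonal to $H^1(\mathcal B)$, they are realised by a class in $H^1(B)$ which is unramified elsewhere.
\end{enumerate}

\subsection{Descent for a cyclic cover}\label{covers}

Let $C$ be a curve of genus $g$ over a number field or local field $k$. Fix an effective divisor $D\ne0$ and put $n=p\deg D$. Let $f_0,f_1\in H^0(C,\cO(pD))$, with $\dv f_i=B_i-pD$. We assume that $B=B_0+B_1$ is reduced and disjoint from $D$. Put
\[
f=f_0/f_1,\qquad U=C-B,\qquad a_b=\ord_bf=\pm1\quad(b\in B).
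\]
Let $Y\to C$ be the cover obtained by adjoining $\sqrt[p]f$, and let $P$ be its Prym variety. Thus $\dim P=(p-1)(g-1+n)$.

The residue map fits in an exact sequence
\[
\Div(B)/p\longrightarrow H^2(C)\longrightarrow H^2(U)\xrightarrow{\ \partial\ }H^1(B).
\]
We normalise its sign at each point of $B$ so that, for a function $h$ defining a class in $H^1(U)$,
\begin{equation}\label{tame}
\partial(f\cup h)_b=\bigl(h\,f^{-a_b\ord_bh}\bigr)(b).
\end{equation}
In particular $\partial(f\cup H^1(C))$ is the image $\cH$ of $H^1(C)$ in $H^1(B)$. Put
\[
w_f=\partial(f\cup f_0)=\partial(f\cup f_1)=(f_1|_{B_0},f_0|_{B_1}).
\]
Let $N_i:H^1(B)\to H^1(k)$ be the norm from $B_i$. It kills $\cH$, since $B_i\sim pD$. By Weil reciprocity $N_0w_f=N_1w_f$; we call this class $\rho$.

Let $T^1$ be the norm one torus of $Y_U/U$, and let $T=(\Res_{Y_U/U}\Gm)/\Gm$. The sequence $1\to\mu_p\to T^1\to T\to1$ gives a boundary map $\delta$ from $A=H^1(U,T)$ to $H^2(U)$. Define
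\[
\cK=\delta(A),\qquad \cL=\{x\in H^2(C):x|_U\in\cK\},\qquad\cM=\partial\cK .
\]
A generator $\zeta$ of the covering group makes $A$ a module over the cyclotomic ring $\Z[\zeta]$. Put $\pi=\zeta-1$.

\begin{lemma}\label{descent}\mbox{}
\begin{enumerate}
\item[(a)] A class in $H^2(U)$ lies in $\cK+\Pic(U)/p$ if and only if its Brauer class vanishes on $Y_U$, and $\cK\cap\Pic(U)/p$ consists of the norms from $Y_U$. Hence there is an exact sequence
\[
0\to N\Pic(Y)/p\Pic(C)\to\cL\to\ker(\Br C\to\Br Y)\to0 .
\]
\item[(b)] We have $\cK\cong A/\pi A$, $\delta(A[\pi])=f\cup H^1(U)$ and $\dim A[\pi]=\dim H^1(U)-1$.
\item[(c)] If $k$ is a number field and $P(k)$ is infinite, then $\cK\neq f\cup H^1(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that $\cK$ is the kernel of $H^2(U)\to H^2(U,T^1)$, and map the Kummer sequence to $1\to T^1\to\Res\Gm\to\Gm\to1$. The exact sequence follows because the points of $B$ are norms.

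The map $\pi$ identifies $T$ with $T^1$, and then $T^1\to T$ becomes multiplication by $\pi$. So $\cK\cong A/\pi A$, and $A[\pi]$ is the quotient of $H^1(U)$ by $T^1(U)/\pi=\mu_p$. The composite $H^1(U)\to A\to H^2(U)$ is the boundary map of the extension $T[\pi^2]$, whose class is a non-zero multiple of $f$. This gives (b).

Finally, $A$ contains $\Pic(Y_U)/\Pic(U)$ with quotient contained in $\Br(U)[p]$. Over a number field this subgroup is finitely generated, of the same rank as $P(k)$. So in (c) the group $A/A_{\rm tors}$ is a non-zero lattice, and $A\ne\pi A+A[\pi]$.
\end{proof}

Now let $k$ be a number field, and let $\xi\in H^2(C)$ lift a locally trivial Brauer class. We want a cover with $\xi\in\cL$. The groups $\cL$ and $\cM$ lie in Selmer groups $\cS$ and $\cV$, defined by their local analogues, and in fact lie in the left and right kernels of a pairing $\cS\times\cV\to\F_p$. In Section~\ref{global} we multiply $f$ by a constant so that the right kernel is $\partial(f\cup H^1(U))$ and the left kernel is contained in $\F_p\xi$. If $P(k)$ is infinite, Lemma~\ref{descent}(c) then forces $\xi\in\cL$. The auxiliary primes for this come from Section~\ref{cohomology}, and the local conditions are studied in Section~\ref{local}.

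\section{Galois cohomology}\label{cohomology}

\emph{In this section $C$, $B_0$ and $B_1$ are defined over a number field $\Omega$, and:}
\begin{enumerate}
\item[(G1)] $C$ has a rational point $o$, and Galois acts trivially on $H^1(C_{\overline\Omega})$;
\item[(G2)] the splitting field of $B$ has Galois group $S_n\times S_n$;
\item[(G3)] $H^1(C)\to H^1(B_i)$ is injective for $i=0,1$.
\end{enumerate}
Let $\Lambda\subseteq H^1(C)$ be the space of classes vanishing at $o$. It has dimension $2g$, and
\begin{equation}\label{LH}
H^1(C)=H^1(\Omega)\oplus\Lambda,\qquad H^2(C)=H^2(\Omega)\oplus\bigl(H^1(\Omega)\otimes\Lambda\bigr)\oplus\F_p[o].
\end{equation}

\begin{lemma}\label{injective}\mbox{}
\begin{enumerate}
\item[(a)] Conditions \textup{(G1)--(G3)} persist over any finite Galois $p$-extension of $\Omega$.
\item[(b)] If $C$ and $B_i$ descend to a subfield $L$ with $\Omega/L$ Galois, then restriction $H^2(C_L,B_i)\to H^2(C_\Omega,B_i)$ on relative cohomology is injective. In particular $H^1(B_{i,L})/H^1(C_L)$ injects into $H^1(B_{i,\Omega})/H^1(C_\Omega)$.
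\end{enumerate}
\end{lemma}

\begin{proof}
The group $S_n\times S_n$ has no quotient of order $p$, so (G2) persists. The relative $H^0$ vanishes over every field, so the relative $H^1$ satisfies Galois descent. Given (G2), condition (G3) says that $H^1(C,B_i)=0$. A non-zero $\F_p$-representation of a $p$-group has invariants, which gives (a). Part (b) follows from the Hochschild--Serre spectral sequence.
\end{proof}

The next result controls any number of classes at a single prime. Compare \cite[\S3]{Man}, which treats irreducible modules.

\begin{proposition}\label{cheb}
Let $\sigma$ be a linear form on $H^1(\Omega)$. For $i=0,1$ and $1\le j\le m_i$, where $m_i\le n-2$, let $\phi_{ij}$ be a linear form on $H^1(B_i)$ extending $\sigma$. Fix finitely many classes in these spaces. Then there are infinitely many places of $\Omega$ of degree one at which:
\begin{itemize}
\item $B_i$ consists of rational points $b_{i1},\dots,b_{im_i}$ and one further closed point;
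\item the fixed classes are unramified, and their values on Frobenius are given by $\sigma$ and, at $b_{ij}$, by $\phi_{ij}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E$ be the splitting field of $B$, and choose distinct points $b_{ij}\in B_i(E)$. We claim that a relation $c+\sum w_{ij}(b_{ij})=0$ in $H^1(E)$, with $c\in H^1(\Omega)$ and $w_{ij}\in H^1(B_i)$, forces every $w_{ij}$ to lie in $H^1(\Omega)$.

Apply the transposition exchanging $b_{ij}$ with an unused point $b'$ of $B_i$. This gives $w_{ij}(b_{ij})=w_{ij}(b')$, so by double transitivity $w_{ij}(b_{ij})$ is Galois invariant. As $p$ is odd, products of symmetric groups have trivial $H^1$ and $H^2$ with coefficients in $\F_p$. Hence the invariants of $H^1(E)$ are $H^1(\Omega)$, and $H^1(B_i)\to H^1(E)$ is injective. The claim follows.

Let $s\in S_n\times S_n$ fix the $b_{ij}$ and permute the remaining points of each $B_i$ cyclically. Write $E^s$ for its fixed field. By the claim, $\sigma$ and the $\phi_{ij}$ define a single linear form on the span in $H^1(E^s)$ of the fixed classes, evaluated at the $b_{ij}$, and this span injects into $H^1(E)$. The corresponding Kummer extension of $E^s$ is therefore disjoint from $E$. So $s$ has a lift acting on it through the given form, and we apply the Chebotarev density theorem.
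\end{proof}

\section{Local conditions}\label{local}

We return to the notation of Section~\ref{covers}. Over a local field we give $H^1(B)$ the pairing $[w,w']=\sum_ba_b(w_b,w'_b)$, a signed sum of Hilbert symbols. If $\iota:H^1(B)\to H^2_c(U)$ is the boundary map, then
\begin{equation}\label{adjoint}
\iota(z)\cup y=\pm[z,\partial y].
\end{equation}

\subsection{Self-duality}

\begin{proposition}\label{selfdual}\mbox{}
\begin{enumerate}
\item[(a)] If $k$ is local, every $x\in\cL$ has a lift to $H^2_c(U)$ orthogonal to $\cK$. If $k$ is a number field, every $x\in\cL$ has a lift orthogonal to $\cK_v$ for all $v$.
\item[(b)] If $k$ is local, then $\cL$ and $\cM$ are Lagrangian.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We use continuous cohomology \cite{Jan}. Let $\Theta$ be the $p$-adic Tate module of $T$. Its fibres are $(\Z_p^p/\Z_p)(1)$, and summing coordinates gives a map $\epsilon:\Theta\to\mu_p$. A class $t\in A$ has a Kummer class $\hat t\in H^2(U,\Theta)$, and $\epsilon(\hat t)=\pm\delta t$.

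For $j:U\to C$ we have $j_*\Theta=j_!\Theta$, and $\epsilon$ induces an isomorphism $R^1j_*\Theta\to R^1j_*\mu_p$. Hence
\[
H^2_c(U,\Theta)\to H^2(U,\Theta)\oplus H^2(C)\to H^2(U)
\]
is exact. So if $x|_U=\epsilon(\hat t)$, the pair $(\hat t,x)$ lifts to some $\hat x\in H^2_c(U,\Theta)$. We show that $\epsilon(\hat x)$ is the required lift.

The form $\beta(s,s')=\sum s_i\sum s_i'-p\sum s_is_i'$ is well defined on $\Theta$, and reduces modulo $p$ to $\epsilon(s)\epsilon(s')$. Let $t'$ be an element of $A$ over the local field in question. It suffices to show that $\beta(\hat x,\hat t')$ vanishes in $H^4_c(U,\Z_p(2))=\Z_p$, and this can be checked after inverting $p$. Then $j_!\Theta$ becomes the trace zero summand of the direct image of $\Q_p(1)$ from $Y$, the form $\beta$ becomes a multiple of the cup product on $Y$, and Kummer classes become rational divisor classes. The cup product of two divisor classes on a curve is zero.

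(b) By (a), $\cL$ is isotropic. The group $\ker(\Br C\to\Br Y)$ is dual to $\Pic(C)/N\Pic(Y)$, so Lemma~\ref{descent}(a) gives $\dim\cL=\dim\Pic(C)/p$. Thus $\cL$ is Lagrangian.

The Brauer class of an element $y\in\cK$ is a symbol $(f,h)$ unramified on $U$. Multiplying $h$ by a norm, we may take it to be a unit along $B$; then $\partial y=h|_B$. Given a second element, with symbol $(f,h')$, consider the residues of $f\cup h\cup h'\in H^3(k(C))$. At a point of $U$, either $f$ is a $p$-th power or the orders of $h$ and $h'$ are divisible by $p$, so the residue vanishes. At $b\in B$ it is $a_b(h(b),h'(b))$. The reciprocity law for $C$ shows that $\cM$ is isotropic.

It remains to count dimensions. Let $m=[k:\Q_p]$, or $m=0$ if the residue characteristic is not $p$. Let $s=\dim\Pic(C)[p]$, so that $\dim H^1(C)=2+m+s$ and $\dim\cL=1+s+mg$. Let $r_0$ and $r_1$ be the dimensions of the kernel and image of $\Div(B)/p\to\Pic(C)/p$. Up to finite groups $A$ is $P(k)$, that is $\Z_p^{m\dim P}$. So by Lemma~\ref{descent}(b),
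\begin{equation}\label{dimK}
\dim\cK=\dim H^1(U)-1+m(g-1+n).
\end{equation}
Since $\dim H^1(U)=\dim H^1(C)+r_0$, we get
\[
\dim\cM=\dim\cK-(\dim\cL-r_1)=r_0+r_1+mn=\tfrac12\dim H^1(B).\qedhere
\]
\end{proof}

\subsection{Good reduction}

For the rest of this section $k$ is local of residue characteristic different from $p$, the curve $C$ has good reduction, and $f_0,f_1$ are integral with non-zero reductions. If $w\in H^1(B)$ is unramified and $e=\sum e_bb$ is a divisor on $B$, we write $w(e)=\sum e_bw_b(\mathrm{Frob}_b)$. We call $f$ \emph{good} if the reduction of $B$ is reduced and disjoint from that of $D$.

\begin{proposition}\label{good}\mbox{}
\begin{enumerate}
\item[(a)] If the reduction of $B$ has a point of multiplicity one, then $\cL=\Pic(C)/p$.
\item[(b)] If $f$ is good, then $\cK$ contains the unramified classes of $H^2(U)$. Their residues are the unramified $w$ with $w(B_0)=w(B_1)$, and these together with $H^1(k)$ span $\cM$.
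\end{enumerate}
\end{proposition}

\begin{proof}
A class in $\Br(C)[p]$ is determined by its residue along the special fibre, which is an everywhere unramified character of that curve. The reduction of $f$ defines a ramified extension, which kills no such non-zero character. So $\Br(C)\to\Br(Y)$ is injective and the norm on Picard groups is onto. This proves (a).

In (b), the curve $Y$ has good reduction. The Brauer class of an unramified element of $H^2(U)$ extends to the smooth model of $Y$, and so vanishes there. By (a) and Lemma~\ref{descent}(a), the element lies in $\cK$. The description of the residues is class field theory for the special fibre. With the constants they span a subspace of $\cM$ of half the dimension of $H^1(B)$.
\end{proof}

\subsection{Ramified twists}

\begin{proposition}\label{ramified}
Let $f$ be good and let $f'=df$, where $d\in k^\times$ has valuation $v(d)$ prime to $p$. Denote the groups attached to $f'$ by $\cK'$, $\cL'$ and $\cM'$.
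\begin{enumerate}
\item[(a)] $\cL'\cap\Pic(C)/p$ is spanned by the closed points of $B$.
\item[(b)] $\cK'$ consists of the classes $f'\cup h$ with $h\in H^1(U)$ unramified.
\item[(c)] For unramified $w$ and $h$ we have $[w,\partial(f'\cup h)]=\pm v(d)\,w(\dv h)$. So an unramified $w$ lies in $\cM'$ if and only if it kills the kernel of $\Div(B)/p\to\Pic(C)/p$, that is, if and only if it is the restriction of an unramified class in $H^1(C)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Modulo $p$, the norms from $Y$ are generated by the points of $B$ and the closed points at which $f'$ is a $p$-th power. Such a point either specialises into $B$, or has ramification index over $k$ divisible by $p$, in which case it specialises to a multiple of $p$. This proves (a).

The map $h\mapsto f'\cup h$ is injective on unramified classes, as one sees from the residue along the special fibre. These classes form a hyperplane in $H^1(U)$, so (b) follows from \eqref{dimK}. Part (c) follows from \eqref{tame} and the fact that $\cM'$ is Lagrangian.
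\end{proof}

\section{Constructing covers with an almost perfect Selmer pairing}\label{global}

In this section $C$ is a curve of genus $g\ge1$ over a number field $K$, and $\xi\in H^2(C)$ is non-zero. Fix a finite Galois extension $\Omega_0/K$ over which (G1) holds, and a quadratic extension $L/K$ not contained in $\Omega_0$. Put $\Omega=\Omega_0L$, and let $\tau$ generate $\mathrm{Gal}(\Omega/\Omega_0)=\mathrm{Gal}(L/K)$.

We apply Section~\ref{covers} over $L$, with $D$ defined over $K$, with $n\ge2g+4$, and with $f_1=\tau f_0$. Since $f\cdot\tau f=1$, the involution $\tau$ lifts to $Y$ and permutes the local conditions. It exchanges $B_0$ and $B_1$. So it anticommutes with $\partial$, reverses the sign of $[\ ,\ ]$, and fixes $w_f$ and $\rho$. Put
\begin{align*}
\cS&=\{x\in H^2(C_L):x\in\cL_v\text{ for all }v\},\\
\cV&=\{w\in H^1(B):w\in\cM_v\text{ for all }v\}.
\end{align*}

The Brauer class of $x\in\cS$ vanishes on each $Y_v$, hence on each $B_v$, hence on $B$. So $x$ has a lift $\tilde x\in H^2_c(U)$. For $w\in\cV$ choose $y_v\in\cK_v$ with $\partial y_v=w$, and set
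\begin{equation}\label{pairing}
\langle x,w\rangle=\sum_v\tilde x\cup y_v .
\end{equation}
Each term is independent of $y_v$, because $\cL_v$ is isotropic. At a good place where $\tilde x$ and $w$ are unramified we can take $y_v$ unramified, and the term vanishes. The sum is independent of $\tilde x$ by \eqref{adjoint} and reciprocity. The global group $\cM$ lies in the right kernel by reciprocity, and $\cL$ lies in the left kernel by Proposition~\ref{selfdual}(a). Finally $\langle\tau x,\tau w\rangle=-\langle x,w\rangle$, so $\cS^\pm$ pairs only with $\cV^\mp$.

\begin{definition}
We call $f_0$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] Conditions (G2) and (G3) hold over $\Omega$.
\item[(A2)] $\xi\in\cS$.
\item[(A3)] There is a non-empty, finite, $\tau$-stable set $\Sigma_0$ of places of $L$, prime to $p$, split over $K$ and unramified in $\Omega$, with two properties. At each $v\in\Sigma_0$ the curve $C$ has good reduction, $\cL_v=\Pic(C_v)/p$ and $p\nmid v(\rho)$. No non-zero class in $\ker(H^1(L)\to H^1(\Omega))$ vanishes at all $v\in\Sigma_0$.
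\end{enumerate}
\end{definition}

\begin{theorem}\label{twist}
Let $f_0$ be admissible. After multiplying $f_0$ by a suitable element of $L^\times$, the pairing \eqref{pairing} has right kernel $\partial(f\cup H^1(U))$ and left kernel contained in $\F_p\xi$.
\end{theorem}

\subsection{Twists}

Since $B_0$ and $B_1$ are irreducible, $H^1(U)$ is spanned by $H^1(C_L)$, $f_0$ and $f_1$. As $N_0w_f=\rho\ne0$, we get $\partial(f\cup H^1(U))=\cH\oplus\F_pw_f$. Put
\[
\cW=\cV/(\cH\oplus\F_pw_f).
\]

We shall work with a finite $p$-extension $\Omega_1$ of $\Omega$ which is Galois over $K$ and unramified above $\Sigma_0$. To begin with, $\Omega_1=\Omega$. At each stage $\Sigma$ denotes a finite $\tau$-stable set of places of $L$, containing $\Sigma_0$ and the places above $p$, and generating the class group. We take it so large that, outside $\Sigma$, the current $f$ is good and $\Omega_1/K$ and all classes chosen so far are unramified.

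By a \emph{twist ramified at $Q$}, where $Q$ is a finite set of places outside $\Sigma$ and split over $K$, we mean the replacement of $f_0$ by $cf_0$, where $c\in H^1(L)^-$ is trivial at $\Sigma$, has valuation $1$ at each $\q\in Q$, and is unramified outside $Q\cup\tau Q$. Objects attached to the twist carry a dash. Up to $p$-th powers, $f'=c^2f$. A twist preserves $\rho$, (A1) and (A3). By Proposition~\ref{good} it changes $\cL_v$ and $\cM_v$ only for $v\in Q\cup\tau Q$.

\begin{lemma}\label{euler}
The groups $\cS$ and $\cW$ are finite, and $\dim\cW^+-\dim\cW^-$ is unchanged by a twist.
\end{lemma}

\begin{proof}
Elements of $\cS$ are unramified outside $\Sigma$, so $\cS$ is finite. Let $\cV_\Sigma$ be the finite group of $w\in H^1(B)$ which are unramified outside $\Sigma$ and lie in $\cM_v$ for $v\in\Sigma$. Such a $w$ is orthogonal to the constants at each $v\in\Sigma$. So $N_0w-N_1w$ is trivial at $\Sigma$ and unramified elsewhere, hence zero. By Proposition~\ref{good}(b), $\cV_\Sigma\subseteq\cV$ and $\cV=\cV_\Sigma+H^1(L)$. Thus $\cW$ is the quotient of $\cV_\Sigma$ by $w_f$ and the classes of $\cH$ unramified outside $\Sigma$.

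Now enlarge $\Sigma$ to serve for both $f$ and $f'$. In $X=\bigoplus_{v\in\Sigma}H^1(B_v)$, let $I$ be the image in \eqref{PT} and let $M=\bigoplus\cM_v$. Both are $\tau$-stable Lagrangians, and the pairing puts $X^+$ and $X^-$ in duality. Hence
\[
\dim(I^+\cap M^+)-\dim(I^-\cap M^-)=\dim I^++\dim M^+-\dim X^+ .
\]
The twist changes $M$ only at split places, so it does not change $\dim M^+$. Therefore it does not change $\dim\cV_\Sigma^+-\dim\cV_\Sigma^-$, and the lemma follows.
\end{proof}

\subsection{Auxiliary primes}

An \emph{auxiliary prime} is a place $\q\notin\Sigma$ of $L$, lying below a chosen degree one place of $\Omega_1$, at which $\rho$ is non-trivial. At such a place $\Pic(C_\q)/p=\F_p\oplus\Lambda^*$, the class of a rational point being its degree together with the values of $\Lambda$ at it. We require each $B_i$ to consist of one closed point of degree greater than one, together with rational points as in one of the following types.
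\begin{description}
\item[Type 0] Points $b_0,\dots,b_{2g}\in B_0$ whose classes form a basis of $\Pic(C_\q)/p$, with $b_0$ in the class of $o$. We put $u=0$.
\item[Type I] The same, and a further point $b\in B_0$ in the class of $b_1$. We put $u=b_1-b$.
\item[Type II] As in type I, but with $b\in B_1$.
\item[Type $\ell$] Here $0\ne\ell\in\Lambda$. We ask for $2g$ points of $B_0$ whose classes form a basis of the hyperplane $\ker\ell\subset\Pic(C_\q)/p$.
\end{description}
Such primes are supplied by Proposition~\ref{cheb}, applied over $\Omega_1$. We write $\sigma$ and $\phi_b$ for the linear forms used there.

Consider a twist ramified at $\q$. The divisors $B_0$ and $B_1$ are trivial in $\Pic(C_\q)/p$. So for types 0, I and II, Proposition~\ref{ramified} gives $\cL'_\q=\cL_\q$ and, for unramified $w$,
\begin{equation}\label{condition}
w\in\cM'_\q\iff w(B_0)=w(B_1)=w(u)=0 .
\end{equation}
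For type $\ell$, the spaces $\cL_\q$ and $\cL'_\q$ are the two Lagrangians containing $\ker\ell$.

\begin{lemma}\label{exist}\mbox{}
\begin{enumerate}
\item[(a)] The image of $H^1(L)^-$ in $H^1(\Omega_1)$ does not contain $\rho$.
\item[(b)] If $H^1(\cO_\Sigma)^-$ vanishes at an auxiliary prime $\q$, there is a twist ramified at $\{\q\}$.
\item[(c)] Let $\q$ be any auxiliary prime and let $c_\q\in H^1(L_\q)$ have valuation $1$. There is a twist ramified at $\{\q,\rr\}$, with component $c_\q$ at $\q$ and with $\rr$ of type $0$. Apart from its type, the only condition on $\rr$ concerns $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $v,\tau v\in\Sigma_0$ the valuations of $\rho$ are equal and non-zero, while those of a class in $H^1(L)^-$ are opposite. Since $\Omega_1$ is unramified there, we get (a). For (b), apply (E) to the valuations $1$ at $\q$ and $-1$ at $\tau\q$, and take the minus part of the resulting class. (Anti-invariant data are always orthogonal to invariant classes.)

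For (c), consider the form $\lambda(e)=(e,c_\q)_\q$ on $H^1(\cO_{\Sigma\cup\{\q,\tau\q\}})^-$. It kills the classes which die in $\Omega_1$, because $\q$ splits in $\Omega_1$. By (a) we can choose $\sigma$ with $\sigma(\rho)\ne0$ and such that $(e,\varpi_\rr)_\rr=-\lambda(e)$ for a uniformiser $\varpi_\rr$. Now apply (E) as before.
\end{proof}

\subsection{Proof of Theorem~\ref{twist}}

We make a sequence of twists, all ramified at auxiliary primes, in four steps.

\medskip\noindent\emph{Step 1: removing classes which come from $C$ on one half of $B$.}
Let $\cN$ be the group of $\ell\in H^1(C_L)$ with $(\ell|_{B_0},0)\in\cV$. By (G3) it injects into $\cV/\cH$, so it is finite.

No twist enlarges $\cN$. Indeed, let $\ell\in\cN'$ and $v\in Q\cup\tau Q$. At $v$, write $\ell$ as $m\varpi$ plus an unramified class, where $\varpi$ is a uniformiser. Since $N_0\ell=0$,
\[
0=[(\ell,0),w_{f'}]_v=m(\varpi,\rho)_v .
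\]
So $m=0$, and $(\ell,0)\in\cM_v$ by Proposition~\ref{good}(b).

Suppose $0\ne\ell\in\cN$. If $\ell$ died over $\Omega$, it would be a constant with $(\ell,\rho)_v=[(\ell,0),w_f]_v=0$ for all $v$, contrary to (A3). So $\ell$ is non-zero in $H^1(\Omega)\oplus\Lambda$, and there is an auxiliary prime of type II with $\ell(b_1)\ne0$. Twisting by Lemma~\ref{exist}(c) removes $\ell$, by \eqref{condition}, and does not change $\cS$.

We may therefore assume from now on that $\cN=0$. By Lemma~\ref{injective}, for any $\Omega_1$ the map
\begin{equation}\label{inj}
\cV/\cH\longrightarrow\bigoplus_{i=0,1}H^1(B_{i,\Omega_1})/H^1(C_{\Omega_1})
\end{equation}
is then injective.

\medskip\noindent\emph{Step 2: balancing the eigenspaces.}
For $\ell\in\Lambda$ and $x\in H^2(C_L)$, let $\gamma_\ell(x)\in H^1(\Omega)$ be the trace of $x\cup\ell$. The map $\gamma_\ell$ commutes with $\tau$. If $x$ is unramified at an auxiliary prime $\q$, then $\gamma_\ell(x)$ vanishes at $\q$ exactly when $x$ lies in $\ker\ell$. The classes $\gamma_\ell(\cS)$ are unramified above $\Sigma_0$, so $\rho$ is not in their span. Hence $\sigma$ can be prescribed freely on them.

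Twist at a prime $\q$ of type $\ell$ and a prime of type 0. For each sign, consider the classes in $H^2(C_L)^\pm$ satisfying the local conditions away from $\q$ and $\tau\q$. By \eqref{PT} their image in $H^2(C_\q)$ is Lagrangian. It therefore induces one of the two isotropic lines in the hyperbolic plane $(\cL_\q+\cL'_\q)/\ker\ell$. This leaves two cases.
\begin{itemize}
\item If $\sigma\circ\gamma_\ell$ is non-zero on $\cS^\pm$, then $\cS'^\pm$ is its kernel.
\item Otherwise $\cS'^\pm=\cS^\pm\oplus\F_px^\pm$, where $x^\pm$ is $\varpi\cup\ell$ plus an unramified class at $\q$.
\end{itemize}

First choose $\q$ so that the second case holds for both signs. Pick $\ell'\in\Lambda$ with $\ell\cup\ell'\ne0$. The classes $\gamma_{\ell'}(x^+)$ and $\gamma_{\ell'}(x^-)$ are ramified above $\q$ and lie in opposite eigenspaces, so they are independent modulo $\gamma_{\ell'}(\cS)$. Twist again, at a prime of type $\ell'$ for which $\sigma\circ\gamma_{\ell'}$ kills the original $\cS$ and exactly one of $x^\pm$. The resulting Selmer group contains the original one, and $\dim\cS^+-\dim\cS^-$ has changed by $2$ in whichever direction we please. By Lemma~\ref{euler} we can thus arrange that
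\[
\Delta=(\dim\cS^+-\dim\cW^-)-(\dim\cS^--\dim\cW^+)
\]
is $0$ or $1$. Put $\cS_0=0$ if $\Delta=0$, and $\cS_0=\F_p\xi\subseteq\cS^+$ if $\Delta=1$. All further primes will be of types 0, I and II, so $\cS$ and $\Delta$ no longer change.

\medskip\noindent\emph{Step 3: creating classes which pair with $\cS$.}
Adjoin to $\Omega$ the $p$-th roots of all the $\gamma_\ell(x)$, for $x\in\cS$, and of their conjugates. Adjoin also enough $p$-power roots of unity to kill the components of $\cS$ in $H^2(\Omega)$. We take the resulting field as $\Omega_1$. By \eqref{LH},
\[
x=\deg(x)[o]\quad\text{in }H^2(C_{\Omega_1})\qquad(x\in\cS).
\]
Fix lifts $\tilde x$ of the elements of $\cS$.

Consider a twist ramified at $\q$, and an unramified $w\in\cM'_\q$. By Proposition~\ref{ramified}(c) we have $w=\ell|_B$ with $\ell\in H^1(C_\q)$ unramified, and we can take $y_\q=f'\cup\ell$. As $\tilde x$ and $f\cup\ell$ are unramified, the term at $\q$ in \eqref{pairing} is
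\begin{equation}\label{term}
\pm2\deg(x)\,w(b_0).
\end{equation}

We now construct a subspace $G\subseteq H^1(B_0)\subseteq H^1(B)$ such that:
\begin{enumerate}
\item[(i)] $N_0G=0$, and $G$ injects into $H^1(B_{0,\Omega_1})/H^1(C_{\Omega_1})$;
\item[(ii)] $G\subseteq\cV$;
\item[(iii)] no non-zero element of $\cS$ is orthogonal to $G$.
\end{enumerate}
Start with $G=0$. At every new auxiliary prime we require the current $G$ to vanish at $b_0$, as (i) permits. Then \eqref{term} vanishes for $w\in G\oplus\tau G$, and by symmetry so does the term at $\tau\q$. So a twist does not change $\langle x,w\rangle$ for any $w\in G\oplus\tau G$ which remains in $\cV$.

Suppose (i) and (ii) hold, and let $0\ne x\in\cS$ be orthogonal to $G$. Choose $\q$ of type I such that $\phi_{b_1}-\phi_b$ kills $H^1(B_{0,L})+H^1(C_{\Omega_1})$. Thus $e(u)=0$ for all $e\in H^1(B_{0,L})$ unramified outside $\Sigma$.

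If $\deg x=0$, we impose one more condition. Over $\Omega_1$ we have $\tilde x=\iota(z_0,z_1)$. If $z_0$ lay in $H^1(B_{0,L})+H^1(C_{\Omega_1})$, some lift of $x$ to $H^2(C_L,B_0)$ would die over $\Omega_1$, and Lemma~\ref{injective}(b) would give $x=0$. So we can require $z_0(u)\ne0$.

By (E) there is a class $w\in H^1(B_0)$ which is trivial at $\Sigma$, has valuations $1$ and $-1$ at the places $b_1$ and $b$ above $\q$, and is unramified elsewhere. Its norm is unramified and trivial at $\Sigma$, hence zero. Classes from $H^1(C_{\Omega_1})$ have the same valuation at all points of $B_0$ above $\q$, and $G$ is unramified there. So (i) holds for $G+\F_pw$.

We claim that $w\in\cM'_\q$ for a suitable $c_\q$. By Proposition~\ref{ramified}(b) we need $[w,\partial(f'\cup h)]_\q=0$ for all unramified $h\in H^1(U_\q)$. These are spanned by the unramified classes of $H^1(C_\q)$, by $f_0$ and $f_1$, and by one class $h_u$ with divisor $u$.
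\begin{itemize}
\item For $h\in H^1(C_\q)$ the pairing is $\pm h(u)=0$.
\item For $h=f_0$ or $f_1$, the component of $\partial(f'\cup h)$ on $B_0$ is $f_1|_{B_0}$ plus a constant. The pairing vanishes because $f_1|_{B_0}$ is unramified outside $\Sigma$ and $N_0w=0$.
\item For $h=h_u$, multiply $f'$ by a unit $e$. By \eqref{tame}, this changes the pairing by $\pm2e(\mathrm{Frob})$. So the pairing vanishes for one choice of $c_\q$.
\end{itemize}

Twist by Lemma~\ref{exist}(c), with this $c_\q$. At $\tau\q$ and $\tau\rr$ the scheme $B_0$ is a single unramified closed point, so there $w$ and the classes of $G$ are trivial, their norms being zero. With \eqref{condition}, this shows that $G+\F_pw\subseteq\cV'$. Only $\q$ and $\rr$ contribute to $\langle x,w\rangle$. If $\deg x=0$, then \eqref{adjoint} and \eqref{term} give $\langle x,w\rangle=\pm z_0(u)\ne0$. If $\deg x\ne0$, the term at $\q$ is fixed before $\rr$ is chosen. By (i) the value $w(b_0)$ at $\rr$ is at our disposal, and by \eqref{term} we can again make $\langle x,w\rangle\ne0$. Repeating this, we obtain (iii).

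\medskip\noindent\emph{Step 4: removing the surplus.}
Choose a $\tau$-stable subspace $\cV_0\subseteq G\oplus\tau G$ which the pairing maps isomorphically onto the annihilator of $\cS_0$ in the dual of $\cS$. It injects into $\cW$. By the choice of $\cS_0$,
\[
\dim\cW^+-\dim\cV_0^+=\dim\cW^--\dim\cV_0^- .
\]
If this number is zero, the theorem is proved. Otherwise we find a twist which lowers $\dim\cW^-$ and keeps $\cV_0$ inside $\cV$. By Lemma~\ref{euler} and Step 3 the displayed equality and the pairing on $\cS\times\cV_0$ persist, so induction completes the proof.

Choose $z^\pm\in\cV_\Sigma^\pm$ with non-zero images in $\cW/\cV_0$. By \eqref{inj} and Lemma~\ref{exist}(a), there is an auxiliary prime $\q$ of type II at which $H^1(\cO_\Sigma)^-$ vanishes, and for which the form $w\mapsto w(u)$ kills $\cV_0$ and $w_f$ but neither of $z^\pm$. Twist at $\q$ alone. By \eqref{condition} we have $\cV_0\subseteq\cV'$ and $z^-\notin\cV'$. It remains to show that $\cV'^-\subseteq\cV^-$.

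Let $w'\in\cV'^-$. For $w\in\cV^+$ the pairing $[w,w']_v$ vanishes away from $\q$ and $\tau\q$, and takes the same value at these two places. By reciprocity $[w,w']_\q=0$. At $\q$ write $w'=\partial(f'\cup h)$, with $h$ unramified and
\[
\dv h=\lambda_0B_0+\lambda_1B_1+\lambda u .
\]
Then $w(\dv h)=0$ for $w=w_f$ and for $w=z^+$, by Proposition~\ref{ramified}(c). The first equation reads $(\lambda_0+\lambda_1)\sigma(\rho)=0$. Since $z^+(B_0)=z^+(B_1)$, the second then gives $\lambda=0$. So $h-\lambda_0f'\in H^1(C_\q)$, and $w'$ is the restriction of this class to $B$. Hence $w'\in\cM_\q$. By symmetry $w'\in\cM_{\tau\q}$, and so $w'\in\cV^-$. \qed

\section{Splitting Brauer classes}

\subsection{Covers whose Prym varieties have positive rank}

Keep the notation of Section~\ref{global}. Extending $\tau$ by $\sqrt[p]f\mapsto1/\sqrt[p]f$, we descend $Y$ and $P$ to $K$. Write $J$ and $J_Y$ for the Jacobians of $C$ and $Y$, and $c_v$ for Tamagawa numbers over $L$. From here on we assume the finiteness hypothesis of the Main Theorem.

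\begin{lemma}\label{rank}
Suppose that $L/K$ is unramified everywhere and that $P(L)$ is finite. Then
\[
\rk J(L)\equiv\sum_{v\text{ inert}}\ord_p\frac{c_v(J_Y)}{c_v(J)}\pmod2 .
\]
\end{lemma}

\begin{proof}
For an abelian variety $X/k$, let $\mathrm{BSD}(X/k)$ be the leading term predicted by the Birch--Swinnerton-Dyer formula. It is invariant under isogeny \cite[I.7]{ADT} and Weil restriction \cite{Mil}. For $X/K$ with quadratic twist $X^L$, put
\[
\beta(X)=\frac{\mathrm{BSD}(X/L)}{\mathrm{BSD}(X/K)^2}=\frac{\mathrm{BSD}(X^L/K)}{\mathrm{BSD}(X/K)} .
\]
The isogeny $\zeta-\zeta^{-1}$ of $P_L$ anticommutes with $\tau$, so $P$ is isogenous to $P^L$. Thus $\beta(P)=1$ and $\beta(J_Y)=\beta(J)$.

Let $X$ be a Jacobian. Since $K$ is totally imaginary and $L/K$ is unramified, the periods and discriminants cancel in $\beta(X)$. Torsion and split places contribute squares. The order of the Tate--Shafarevich group is a square or twice a square \cite{PoS}. So, up to a rational number of even $p$-adic valuation,
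\[
\beta(X)=\frac{\Reg(X/L)}{\Reg(X/K)^2}\prod_{v\text{ inert}}c_v(X).
\]
For $k=K$ or $L$, the pullback $J(k)\to J_Y(k)$ has finite kernel and cokernel and multiplies the height pairing by $p$. Hence $\Reg(J_Y/k)/\Reg(J/k)$ is $p^{\rk J(k)}$ times a rational square. The lemma follows.
\end{proof}

\begin{proposition}\label{start}
Let $C/K$ have genus $g\ge1$, and let $0\ne\xi\in H^2(C)$ lie in $\Pic(C_v)/p$ for all $v$. After replacing $K$ by a quadratic extension, we can choose $\Omega_0$, $L$ and an admissible $f_0$ such that, for every $c\in L^\times$, the Prym variety attached to $cf_0$ has infinitely many $L$-points.
\end{proposition}

\begin{proof}
Choose any $\Omega_0$ and $L$ as in Section~\ref{global}, and choose $D$ with $n\ge p^{2g}+2g+1$. The possible $f_0$ are the $K$-points of an affine space whose geometric points are the pairs $(f_0,f_1)$. Let $\mathbb W$ be the open subset where $f_0f_1\ne0$ and $B$ has a point of multiplicity one. A divisor $B$ with no such point is supported on at most $n$ points, so the complement of $\mathbb W$ has codimension at least $2$. An open subset of affine space with this property satisfies strong approximation away from the archimedean places \cite{CX}.

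Let $S$ be a finite set of places of $K$, containing those above $2p$, outside which $C$ has good reduction, $\Omega$ is unramified and $\mathbb W$ has integral points. Call a reduction \emph{nodal} if $B_0$ and $B_1$ reduce to reduced divisors which avoid $D$ and have exactly one common point. Nodal pairs form a geometrically irreducible variety over $K$. We impose the following conditions, with (b)--(e) at distinct large places outside $S$.
\begin{enumerate}
\item[(a)] At $v\in S$, the function $f_0$ is so close to $1$ that $f$ is a $p$-th power on the support of a fixed divisor, disjoint from $D$, representing $\xi_v$. At all $v\notin S$, it is an integral point of $\mathbb W$.
\item[(b)] Each conjugacy class of $S_n\times S_n$ occurs as the Frobenius on $B$ at a good place split in $\Omega$.
\item[(c)] At one good place split in $\Omega$, the divisor $B_0$ contains a rational point in every class of degree one in $\Pic(C_v)/p$.
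\item[(d)] At a non-empty finite set of places split in $L$, the reduction is nodal and $v(\rho)=1$. These places detect every non-zero class in $\ker(H^1(L)\to H^1(\Omega))$.
\item[(e)] At one place $v_0$ inert in $L$, the reduction is nodal.
\end{enumerate}
These are open conditions, and they can be met by the Lang--Weil estimates. For (b) we use that the divisors in $|pD|$ have geometric monodromy group $S_n$. For (d) we adjust the valuation of $\rho$ by adding a small constant to $f_1$. So strong approximation gives an $f_0$. It also gives an $f_0^\sharp$ which satisfies (a)--(d) and is good at $v_0$.

Both are admissible. Condition (b) gives (G2), since no proper subgroup of a finite group meets every conjugacy class. By (c), no non-zero element of $\Lambda$ is constant on $B_0$, or on $B_1=\tau B_0$, and this gives (G3). Condition (a) and Proposition~\ref{good}(a) give (A2), and (d) gives (A3).

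Now choose a quadratic extension $K_1/K$ ramified at $v_0$. We require that $K_1\otimes K_v\cong L\otimes K_v$ at the places of $S$, and at the places other than $v_0$ where either cover has bad reduction. The field $\Omega$ and the splitting fields of both branch loci are unramified at $v_0$, so $K_1$ is disjoint from their compositum. As $p$ is odd, admissibility survives base change to $K_1$, which we now make. Then $L/K$ is unramified everywhere, and there is a single place above $v_0$, which is inert. All inert places are prime to $p$, the curve $C$ has good reduction at them, and both covers have good reduction at those not above $v_0$.

At an inert place $v$, let $q$ be the order of the residue field of $K$. Then $p\mid q-1$, so $p\nmid q+1$, and elements of norm one in $L_v$ or in its residue field are $p$-th powers. Replacing $f_0$ by $cf_0$ multiplies $f$ by $c/\tau c$, and so does not change $Y$ over $L_v$.

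It remains to compute $c_v(J_Y)$ above $v_0$. For $f_0^\sharp$ it is $1$. For $f_0$, separate the zero and the pole which meet by attaching a line to the special fibre of $C$, at a node of some thickness $m$. The normalisation of this model in $Y$ is semistable. Its special fibre has two geometrically irreducible components, joined by $p$ nodes of thickness $m$. These nodes are rational, because the value of the reduction of $f$ at the point below them has norm one. So the component group is constant of order $pm^{p-1}$ \cite[\S9.6]{BLR}, and $\ord_pc_v(J_Y)$ is odd.

The sum in Lemma~\ref{rank} is therefore odd for all multiples of $f_0$ and even for all multiples of $f_0^\sharp$. For one of the two it differs in parity from $\rk J(L)$, and that one has the required property.
\end{proof}

\subsection{Proof of the first part of the main theorem}\label{partone}

By primary decomposition we may assume that $\per(\alpha)$ is a power of $p$. Local triviality is preserved by finite extensions. If $\per(\alpha)=p^k$, then over a splitting field of $p^{k-1}\alpha$ the period of $\alpha$ divides $p^{k-1}$. So by induction it suffices to treat $\per(\alpha)=p$. Extensions of degree prime to $p$ do not change the index, so we may assume that $\mu_p\subset K$ and, passing to a double cover, that $g\ge1$.

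The residues of $\alpha$ are everywhere locally trivial characters, so they vanish and $\alpha\in\Br(C)$. Lift $\alpha$ to $\xi\in H^2(C)$. Then $\xi$ lies in $\Pic(C_v)/p$ for all $v$. Apply Proposition~\ref{start} and then Theorem~\ref{twist}.

By Lemma~\ref{descent}(c) there is a class $y\in\cK$ outside $f\cup H^1(U)$. Its residue lies in the right kernel of the pairing, so after subtracting an element of $f\cup H^1(U)$ we have $\partial y=0$ and $y\neq0$. Then $y$ is the restriction of a non-zero $x\in\cL$. This class lies in the left kernel, and so is a non-zero multiple of $\xi$. By Lemma~\ref{descent}(a), $\alpha$ vanishes over $L(Y)$. This is an extension of $K(C)$ of degree $2p$, so $\ind(\alpha)=p$. \qed

\subsection{Classes which are not locally trivial}

The reductions of Section~\ref{partone} apply to the second part of the Main Theorem as well. So it follows from the first part and the next proposition, which does not use the finiteness hypothesis. The proof uses spectral curves, as in \cite{BNR}.

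\begin{proposition}
Let $\mu_p\subset K$ and let $\alpha\in\Br(K(C))$ have period $p$. Then $\alpha$ becomes locally trivial over an extension of $K(C)$ of degree $p^2$.
\end{proposition}

\begin{proof}
Let $R$ be a non-empty finite set of closed points outside which $\alpha$ is unramified, and let $t\in K(C)$ be a uniformiser at each of them. Over the completion at $r\in R$ we have $\alpha=\alpha_r+(u_r,t)$, with $\alpha_r\in\Br(K(r))[p]$. By class field theory and weak approximation, there is a function $c$, invertible along $R$, such that each $K(r)(\sqrt[p]c)$ has degree $p$ and splits $\alpha_r$. Put
\[
\Phi_0=(y^p-c)^p-t .
\]

Fix an effective divisor $D\ne0$ disjoint from $R$. For $m$ large, let $\mathbb A$ be the affine space of polynomials
\[
\Phi=y^{p^2}+\sum_{i=1}^{p^2}s_iy^{p^2-i},\qquad s_i\in H^0(C,\cO(imD)),
\]
with $\Phi\equiv\Phi_0\pmod{t^2}$ along $R$. Each defines a cover $Z_\Phi\to C$ of degree $p^2$ inside the total space of $\cO(mD)$. Above $R$ it has an equation
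\begin{equation}\label{root}
(y^p-c)^p=t(1+th)
\end{equation}
with $h$ regular. So $Z_\Phi$ has a single point above $r$. It is smooth there, with residue field $K(r)(\sqrt[p]c)$, and $t$ is a $p$-th power in the completed local ring. In particular $Z_\Phi$ is integral, and its completion above $r$ splits $\alpha$.

Choose a finite set $S$ of places, independent of $m$ and containing those above $p$, such that the following hold over $\cO_S$. The curve $C$ has a smooth model $\mathcal C$, the closure $\mathcal R$ of $R$ is \'etale and avoids that of $D$, the class $\alpha$ lies in $\Br(\mathcal C-\mathcal R)$, and near $\mathcal R$ the function $c$ is regular and $t$ is an equation for $\mathcal R$. For $m$ large, $\mathbb A$ has points integral outside $S$.

Let $v\notin S$, and suppose that $\Phi$ is $v$-integral and $Z_\Phi$ is smooth. Let $z$ be a closed point of $Z_\Phi\otimes K_v$ not above $R$. If its image in $C$ does not specialise into $\mathcal R$, then $\alpha(z)=0$. Otherwise the invariant of $\alpha(z)$ is the valuation of $t(z)$ times an element of $\frac1p\Z/\Z$, and this valuation is divisible by $p$ by \eqref{root}. So $\alpha$ vanishes at all these points. They generate the Picard group, so $\alpha$ vanishes on $Z_\Phi\otimes K_v$ by Section~\ref{duality}.

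Now let $v\in S$. Over the function field of a curve over a local field, the index of any Brauer class divides the square of its period \cite{Sal}, \cite[Theorem 1]{PS}. So $\alpha$ is represented over $K_v(C)$ by an algebra of degree $p^2$. At each point above $R$, the \'etale algebra defined by $\Phi_0$ splits the completed algebra, and so embeds in it. This gives an element with reduced characteristic polynomial $\Phi_0$. Choose a sheaf of maximal orders $\mathcal A$ containing these elements in its completions; it is Azumaya away from $R$. Consider the sections $\theta$ of $\mathcal A(mD)$ congruent to them modulo $t^2$. The reduced characteristic polynomial $\Phi$ of such a section lies in $\mathbb A(K_v)$.

For $m$ large, the $1$-jet of $\theta$ at any geometric point outside $R$ is arbitrary. The jets for which $Z_\Phi$ is singular above that point have codimension at least $2$: the value of $\theta$ must lie on the irreducible hypersurface of matrices with a repeated eigenvalue, and for a general such matrix its derivative must satisfy a non-trivial linear condition. So $Z_\Phi$ is smooth for general $\theta$. It then splits $\alpha$, since $\theta$ generates a maximal \'etale subalgebra.

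The same holds for all $\Phi$ in a $v$-adic neighbourhood. Indeed, by \eqref{root} and purity, $\alpha$ extends to the total space of the family of smooth $Z_\Phi$. Lift it to $H^2$ of that space. On our fibre the lift is the class of a divisor, and this divisor extends over an \'etale neighbourhood of $\Phi$. By proper base change, the lift equals the class of the extended divisor over a smaller \'etale neighbourhood, to which the point $\Phi$ still lifts. The $K_v$-points of the latter cover a $v$-adic neighbourhood of $\Phi$.

Strong approximation for $\mathbb A$ now gives $\Phi\in\mathbb A(K)$ which lies in these neighbourhoods for $v\in S$ and is integral outside $S$. The function field of $Z_\Phi$ is the required extension.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNR} A. Beauville, M. S. Narasimhan and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. reine angew. Math. \textbf{398} (1989).

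\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{CX} Y. Cao and F. Xu, \emph{Strong approximation with Brauer--Manin obstruction for toric varieties}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov and P. Swinnerton-Dyer, \emph{Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points}, Invent. Math. \textbf{134} (1998).

\bibitem{DD} T. Dokchitser and V. Dokchitser, \emph{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. \textbf{172} (2010).

\bibitem{DGKM} V. Dokchitser, H. Green, A. Konstantinou and A. Morgan, \emph{Parity of ranks of Jacobians of curves}, arXiv preprint, 2022.

\bibitem{Geh} T. Gehrunger, \emph{The Parity Conjecture for semistable genus-$2$ Jacobians}, arXiv:2612.48326.

\bibitem{IP} J. N. Iyer and R. Parimala, \emph{Period-index problem for hyperelliptic curves}, with an appendix by S. Ramanan, arXiv:2201.12780.

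\bibitem{Jan} U. Jannsen, \emph{Continuous \'etale cohomology}, Math. Ann. \textbf{280} (1988).

\bibitem{Lic} S. Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. \textbf{7} (1969).

\bibitem{L1} M. Lieblich, \emph{Twisted sheaves and the period-index problem}, Compos. Math. \textbf{144} (2008).

\bibitem{L2} M. Lieblich, \emph{Period and index in the Brauer group of an arithmetic surface}, with an appendix by D. Krashen, J. reine angew. Math. \textbf{659} (2011).

\bibitem{L3} M. Lieblich, \emph{The period-index problem for fields of transcendence degree $2$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem{LPS} M. Lieblich, R. Parimala and V. Suresh, \emph{Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants}, Math. Ann. \textbf{360} (2014).

\bibitem{Man} J. Manoharmayum, \emph{Lifting $N$-dimensional Galois representations to characteristic zero}, arXiv preprint, 2013.

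\bibitem{MR1} B. Mazur and K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. \textbf{166} (2007).

\bibitem{MR2} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010).

\bibitem{Mil} J. S. Milne, \emph{On the arithmetic of abelian varieties}, Invent. Math. \textbf{17} (1972).

\bibitem{ADT} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.

\bibitem{PS} R. Parimala and V. Suresh, \emph{Period-index and $u$-invariant questions for function fields over complete discretely valued fields}, Invent. Math. \textbf{197} (2014).

\bibitem{PoS} B. Poonen and M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. \textbf{150} (1999).

\bibitem{Ram} R. Ramakrishna, \emph{Lifting Galois representations}, Invent. Math. \textbf{138} (1999).

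\bibitem{Sai} S. Saito, \emph{A global duality theorem for varieties over global fields}, in Algebraic $K$-theory: connections with geometry and topology, Kluwer, 1989.

\bibitem{Sal} D. J. Saltman, \emph{Division algebras over $p$-adic curves}, J. Ramanujan Math. Soc. \textbf{12} (1997); correction, \textbf{13} (1998).

\bibitem{SD} P. Swinnerton-Dyer, \emph{The solubility of diagonal cubic surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{34} (2001).

\end{thebibliography}

\end{document}
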